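\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bigabs}[1]{\bigl\lvert#1\bigr\rvert}
\newcommand{\bignorm}[1]{\bigl\lVert#1\bigr\rVert}
\newcommand{\term}[1]{{\textit{\textbf{#1}}}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Koml\'os' Theorem in noncommutative $L_p$-spaces]
{Koml\'os' Theorem and unconditional subsequences in noncommutative $L_p$-spaces}
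\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A sequence $(x_n)$ of measurable operators converges almost uniformly to $x$ if $\norm{(x_n-x)e}_\infty\to0$ for projections $e$ whose complements have arbitrarily small trace. We prove that Koml\'os' Theorem holds for this convergence over every semifinite von Neumann algebra. It was previously known for hyperfinite finite algebras and for the weaker, bilateral, convergence. The subsequence theorems of R\'ev\'esz and Chatterji extend as well. By the same method we show that, for every von Neumann algebra $\M$ and $1<p<\infty$, each normalized weakly null sequence in $L_p(\M)$ has an unconditional subsequence. This settles a question of Haagerup, Rosenthal and Sukochev. In fact, every separable subspace of $L_p(\M)$ embeds into a reflexive space with an unconditional basis. Finally, we answer three problems of Gao, Troitsky and Xanthos on Ces\`aro means in Banach lattices, including the domination problem for weakly Banach-Saks operators.
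\end{abstract}

\maketitle

\section{Introduction}

The strong law of large numbers needs no independence if one is willing to pass to a subsequence.

\begin{theorem}[\cite{Komlos:67}]\label{kom}
Over a probability space, every $L_1$-bounded sequence has a subsequence all of whose further subsequences are Ces\`aro convergent almost everywhere to one and the same integrable function.
\end{theorem}

This is the best known instance of the subsequence principle; see \cite{Revesz:65,Chatterji:70,Aldous:77,BKS:26}. Gao, Troitsky and Xanthos \cite{GTX:17} gave it a measure-free form by means of uo-convergence, and extended it to a large class of Banach lattices. Their proof represents the lattice inside some $L_1(\mu)$ and applies Theorem~\ref{kom} there. No such reduction is available for the spaces of measurable operators associated with a von Neumann algebra~$\M$, where the role of a.e.\ convergence is played by almost uniform convergence.

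In that setting, Randrianantoanina \cite{Ran:03} proved Koml\'os' Theorem for \emph{hyperfinite} finite algebras and for \emph{bilateral} almost uniform convergence. For general algebras, the versions known to us give only convergence in measure; see \cite{Ran:03,DDS:07}. The usual proofs approximate a weakly null sequence by martingale differences over finite $\sigma$-algebras, and the operator form of this step requires hyperfiniteness. In the present paper we do without this step.

We now describe the contents. In Section~\ref{sec:au}, we prove two one-sided maximal inequalities which involve no conditional expectations. They show that a series with square summable $L_2$-norms converges almost uniformly as soon as each term is nearly orthogonal to finitely many operators built from the preceding terms. For weakly null sequences, this can always be arranged.

Section~\ref{sec:komlos} contains our main result, which removes both restrictions in~\cite{Ran:03}.

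\begin{theorem}\label{main}
Let $\M$ be a von Neumann algebra with a faithful normal semifinite trace, and let $(x_n)$ be bounded in $L_1(\M)$. Then there are $g\in L_1(\M)$ and a subsequence of $(x_n)$ such that the Ces\`aro means of each further subsequence converge to $g$ almost uniformly.
\end{theorem}

The passage from bilateral to one-sided convergence is not a formality: $L_1$-bounded martingales converge in the former sense \cite{Cuculescu:71}, but need not converge in the latter \cite{HR}. We obtain Theorem~\ref{main} together with Chatterji's theorem for $L_p(\M)$, $0<p<2$, and deduce a counterpart of \cite[Theorem~5.9]{GTX:17} for symmetric spaces of operators.

In Section~\ref{sec:unc}, we turn to the norm form of the subsequence principle. If $\M$ is commutative or hyperfinite and $1<p<\infty$, then every normalized weakly null sequence in $L_p(\M)$ has an unconditional subsequence, because martingale differences are unconditional~\cite{PX:97}. For $p>2$, the same follows in general from the Kade\v c-Pe{\l}czy\'nski alternative; see \cite{HRS:03,RX:03}. The case of general $\M$ and $1<p<2$ was left open by Haagerup, Rosenthal and Sukochev \cite{HRS:03}. We settle it, and prove more.

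\begin{theorem}\label{main-unc}
Let $\M$ be any von Neumann algebra and $1<p<\infty$. Every separable subspace of $L_p(\M)$ is isomorphic to a subspace of a reflexive space with an unconditional basis. In particular, every normalized weakly null sequence in $L_p(\M)$ has an unconditional subsequence.
\end{theorem}

Section~\ref{sec:BL} is independent of the others. There we answer Problems 5.26, 5.27 and~6.22 of \cite{GTX:17}. The pre-Koml\'os and Koml\'os properties agree for sequentially boundedly uo-complete Banach lattices, and convex Koml\'os sets are always bounded. On the other hand, domination fails for weakly Banach-Saks operators, even when both lattices and their duals are order continuous.

\section{Almost uniform convergence and maximal inequalities}\label{sec:au}

In this section and the next, $\M$ is a von Neumann algebra with a faithful normal semifinite trace~$\tau$, and $L_0(\M)$ is the $*$-algebra of $\tau$-measurable operators. The facts in this paragraph may be found in \cite{FK:86,PX:03}. We write $\norm{x}_\infty$ for the (possibly infinite) operator norm, $\norm{x}_p=\tau(\abs{x}^p)^{1/p}$, and $e^\perp=1-e$ for a projection~$e$. Spectral projections are denoted by $\chi(\abs{x}>\lambda)$, etc. The singular value function
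\begin{displaymath}
  \mu_t(x)=\inf\bigl\{\norm{xe}_\infty : e\text{ is a projection},\ \tau(e^\perp)\le t\bigr\}
\end{displaymath}
satisfies $\mu_t(x^*)=\mu_t(x)$, $\mu_t(axb)\le\norm{a}_\infty\norm{b}_\infty\mu_t(x)$ and $\mu_{s+t}(x+y)\le\mu_s(x)+\mu_t(y)$, as well as
\begin{displaymath}
  \norm{x}_p^p=\int_0^\infty\mu_t(x)^p\,dt
  \quad\text{and}\quad
  \norm{xy}_1\le\int_0^\infty\mu_t(x)\mu_t(y)\,dt.
\end{displaymath}
The space $L_0(\M)$ is complete for convergence in measure, and closed balls of $L_p(\M)$, $0<p\le\infty$, are closed in measure. For projections, $\tau\bigl(\bigvee p_n\bigr)\le\sum\tau(p_n)$.

\begin{definition}
A sequence $(x_n)$ in $L_0(\M)$ converges to $x$ \term{almost uniformly} (a.u.) if for every $\varepsilon>0$ there is a projection $e\in\M$ with $\tau(e^\perp)\le\varepsilon$ and $\norm{(x_n-x)e}_\infty\to0$. Asking only that $\norm{e(x_n-x)e}_\infty\to0$ defines \term{bilateral} almost uniform convergence.
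\end{definition}

Almost uniform convergence is linear and implies convergence in measure. If $\M=L_\infty(\mathbb P)$, then it is a.e.\ convergence by Egorov's Theorem, and hence it is uo-convergence by \cite[Proposition~3.1]{GTX:17}. The next lemma is routine.

\begin{lemma}\label{routine}
Let $(s_n)$ and $(d_n)$ be sequences in $L_0(\M)$.
\begin{enumerate}
\item\label{r-cauchy} Suppose that for every $\varepsilon>0$ there are $m$ and a projection $e$ such that $\tau(e^\perp)\le\varepsilon$ and $\norm{(s_n-s_m)e}_\infty\le\varepsilon$ for all $n\ge m$. Then $(s_n)$ converges a.u.
\item\label{r-BC} If there are projections $p_n$ such that $\sum\tau(p_n)<\infty$ and $\sum\norm{d_np_n^\perp}_\infty<\infty$, then $\sum d_n$ converges a.u.
\item\label{r-kron} If $s_n\to s$ a.u., then the Ces\`aro means of $(s_n)$ converge a.u.\ to~$s$. If $0<\gamma_n\uparrow\infty$ and $\sum d_n/\gamma_n$ converges a.u., then $\gamma_m^{-1}\sum_{n\le m}d_n\to0$ a.u.
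\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{r-cauchy} The sequence is Cauchy in measure; let $s$ be its limit. Then $\norm{(s_n-s)e}_\infty\le2\varepsilon$ for $n\ge m$. Use this with $2^{-j}\varepsilon$ in place of~$\varepsilon$, for all $j\ge1$, and take the infimum of the resulting projections.

\eqref{r-BC} Apply \eqref{r-cauchy} with $e=\bigl(\bigvee_{n>m}p_n\bigr)^\perp$ and $m$ large.

\eqref{r-kron} A fixed element of $L_0(\M)$ multiplied by a null sequence of scalars tends to zero a.u., so finitely many terms may be ignored. After multiplication on the right by a projection witnessing the convergence, all but finitely many terms lie in the Banach space~$\M$. Now apply the lemmas of Ces\`aro and Kronecker in that space.
\end{proof}

Our main tool is the following construction. We add the terms of a series one by one and, after each addition, discard the large spectral part of the sum.

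\begin{definition}\label{def:red}
Let $(d_n)$ be a finite or infinite sequence of self-adjoint elements of $L_0(\M)$ and let $\lambda>0$. Put $q_0=0$ and
\begin{displaymath}
  p_n=\chi\bigl(\abs{q_{n-1}+d_n}>\lambda\bigr),\qquad q_n=(q_{n-1}+d_n)p_n^\perp.
\end{displaymath}
We call $q_1,q_2,\dots$ the \term{$\lambda$-reduced sums} of $(d_n)$.
\end{definition}

Note that $q_n$ is self-adjoint, $\norm{q_n}_\infty\le\lambda$, and $q_n$ depends only on $\lambda$ and $d_1,\dots,d_n$.

\begin{theorem}\label{max}
In the notation of Definition~\ref{def:red}, let $e=\bigl(\bigvee_np_n\bigr)^\perp$. Then $\norm{(d_1+\dots+d_n)e}_\infty\le\lambda$ for every~$n$. Moreover,
\begin{enumerate}
\item\label{max1} if all $d_n$ are positive and lie in $L_1(\M)$, then $\lambda\tau(e^\perp)\le\sum_n\norm{d_n}_1$;
\item\label{max2} if all $d_n$ lie in $L_2(\M)$, then so do all~$q_n$, and
\begin{displaymath}
  \lambda^2\tau(e^\perp)\le\sum_n\Bigl(\norm{d_n}_2^2+2\bigabs{\tau(q_{n-1}d_n)}\Bigr).
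\end{displaymath}
\end{enumerate}
\end{theorem}

\begin{proof}
Put $r_n=(q_{n-1}+d_n)p_n$. Then $\abs{r_n}\ge\lambda p_n$ and $q_n+r_n=q_{n-1}+d_n$, so that
\begin{equation}\label{eq:tele}
  d_1+\dots+d_n=q_n+r_1+\dots+r_n.
\end{equation}
Since $r_ke=0$ for all~$k$, we get $(d_1+\dots+d_n)e=q_ne$. This gives the first claim.

In case \eqref{max1}, all $q_n$ and $r_n$ are positive by induction. By~\eqref{eq:tele},
\begin{displaymath}
  \lambda\sum_{k\le n}\tau(p_k)\le\sum_{k\le n}\tau(r_k)\le\sum_{k\le n}\tau(d_k).
\end{displaymath}
In case \eqref{max2}, $q_n$ and $r_n$ lie in $L_2(\M)$ by induction, and $q_nr_n=0$. Hence
\begin{displaymath}
  \norm{q_n}_2^2+\lambda^2\tau(p_n)\le\norm{q_n+r_n}_2^2
  =\norm{q_{n-1}}_2^2+2\tau(q_{n-1}d_n)+\norm{d_n}_2^2,
\end{displaymath}
and we sum over~$n$. In both cases, it remains to use $\tau(e^\perp)\le\sum\tau(p_n)$.
\end{proof}

\begin{remark}
Definition~\ref{def:red} is a relative of Cuculescu's construction \cite{Cuculescu:71}, which we use in Section~\ref{sec:unc}. There, all later terms are compressed by the surviving projection; here they are left intact. Part~\eqref{max2} is a form of Kolmogorov's inequality. One-sided inequalities of this kind were obtained for independent operators in \cite{Batty:79} and for martingales in~\cite{HJP:16}.
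\end{remark}

\begin{corollary}\label{abs}
If $\sum\norm{d_n}_1<\infty$, then $\sum d_n$ converges a.u.
\end{corollary}

\begin{proof}
Splitting each $d_n$ into four positive parts, we may assume that $d_n\ge0$. Given $\varepsilon>0$, pick $m$ with $\sum_{n>m}\norm{d_n}_1\le\varepsilon^2$. Apply Theorem~\ref{max}\eqref{max1} to $(d_n)_{n>m}$ with $\lambda=\varepsilon$, and then Lemma~\ref{routine}\eqref{r-cauchy}.
\end{proof}

The next result replaces approximation by martingale differences. In it, $z(n)$ stands for the $n$-th term of a sequence~$z$.

\begin{theorem}\label{select}
For each $k\in\mathbb N$, let $Z_k$ be a finite set of weakly null sequences in $L_2(\M)$. There exist $n_1<n_2<\cdots$ such that $\sum_kz_k(n_k)$ converges a.u.\ for every choice of $z_k\in Z_k$ satisfying $\sum_k\norm{z_k(n_k)}_2^2<\infty$.
\end{theorem}

\begin{proof}
Replacing each sequence with its real and imaginary parts, we may assume that all operators involved are self-adjoint. Suppose that $n_j$ has been chosen for $j<k$. For any integers $1\le l\le m<k$ and any choice of $z_j\in Z_j$, $m<j<k$, take the last $\frac1l$-reduced sum of
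\begin{displaymath}
  z_{m+1}(n_{m+1}),\ \dots,\ z_{k-1}(n_{k-1});
\end{displaymath}
it is zero if $m=k-1$. These operators form a finite subset $W_k$ of $L_2(\M)$. Choose~$n_k$, larger than the preceding indices, so that
\begin{displaymath}
  \bigabs{\tau\bigl(wz(n_k)\bigr)}\le2^{-k}\quad\text{for all }w\in W_k\text{ and }z\in Z_k.
\end{displaymath}

Now let $d_k=z_k(n_k)$ be as in the statement and let $\varepsilon>0$. Fix $l\ge1/\varepsilon$, and then $m\ge l$ with $l^2\sum_{k>m}\bigl(\norm{d_k}_2^2+2^{1-k}\bigr)\le\varepsilon$. Apply Theorem~\ref{max}\eqref{max2} to $(d_k)_{k>m}$ with $\lambda=\frac1l$. The reduced sum which is paired with $d_k$ belongs to~$W_k$. We obtain a projection $e$ such that $\tau(e^\perp)\le\varepsilon$ and $\norm{(d_{m+1}+\dots+d_n)e}_\infty\le\varepsilon$ for all $n>m$. Lemma~\ref{routine}\eqref{r-cauchy} completes the proof.
\end{proof}

As a first application, we extend the theorem of R\'ev\'esz \cite{Revesz:65}.

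\begin{corollary}\label{revesz}
Every weakly null sequence $(x_n)$ in $L_2(\M)$ has a subsequence $(x_{n_k})$ such that $\sum c_kx_{n_k}$ converges a.u.\ for all $(c_k)\in\ell_2$.
\end{corollary}

\begin{proof}
We may assume that $\norm{x_n}_2\le1$ and $\abs{c_k}\le1$. Let $D_k$ be a finite $4^{-k}$-net of the unit disc, and apply Theorem~\ref{select} with $Z_k=\bigl\{(cx_n)_n : c\in D_k\bigr\}$. Pick $c_k'\in D_k$ with $\abs{c_k-c_k'}\le4^{-k}$. Then $\sum c_k'x_{n_k}$ converges a.u. For $d_k=(c_k-c_k')x_{n_k}$, the projection $\chi(\abs{d_k}>2^{-k})$ has trace at most~$4^{-k}$. Thus $\sum d_k$ converges a.u.\ by Lemma~\ref{routine}\eqref{r-BC}.
\end{proof}

\section{Koml\'os' Theorem for measurable operators}\label{sec:komlos}

Theorem~\ref{main} is the case $p=1$ of the following result. Its commutative version is due to Chatterji, and the truncation scheme in the proof is the classical one from \cite{Komlos:67,Chatterji:70}.

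\begin{theorem}\label{chat}
Let $0<p<2$ and let $(x_n)$ be bounded in $L_p(\M)$. There exist $g\in L_p(\M)$, with $g=0$ if $p<1$, and a subsequence of $(x_n)$ such that every further subsequence $(y_i)$ satisfies
\begin{displaymath}
  m^{-1/p}\sum_{i=1}^m(y_i-g)\to0\quad\text{a.u.}
\end{displaymath}
\end{theorem}

\begin{proof}
Treating the real and imaginary parts one after the other, we may assume that each $x_n$ is self-adjoint and $\norm{x_n}_p\le1$. For a self-adjoint $x$ and $i\in\mathbb N$, put $x^{(i)}=x\chi(\abs{x}^p\le i)$. There is a constant $C_p$ such that $\sum_{i\ge t^p}i^{-2/p}t^2\le C_pt^p$ for all $t>0$. By functional calculus,
\begin{equation}\label{eq:trunc}
  \sum_i\tau\bigl(\chi(\abs{x_n}^p>i)\bigr)\le1
  \quad\text{and}\quad
  \sum_ii^{-2/p}\norm{x_n^{(i)}}_2^2\le C_p.
\end{equation}
By a diagonal process, we may assume that, for every~$i$, as $n\to\infty$,
\begin{displaymath}
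  \tau\bigl(\chi(\abs{x_n}^p>i)\bigr)\to\alpha_i,\qquad
  i^{-2/p}\norm{x_n^{(i)}}_2^2\to\beta_i,
\end{displaymath}
and $x_n^{(i)}\to g_i$ weakly in $L_2(\M)$. Then $i^{-2/p}\norm{g_i}_2^2\le\beta_i$, while \eqref{eq:trunc} yields $\sum\alpha_i\le1$ and $\sum\beta_i\le C_p$. Passing to a subsequence again, we may assume that, whenever $n\ge i$,
\begin{equation}\label{eq:unif}
  \tau\bigl(\chi(\abs{x_n}^p>i)\bigr)\le\alpha_i+2^{-i}
  \quad\text{and}\quad
  i^{-2/p}\norm{x_n^{(i)}}_2^2\le\beta_i+2^{-i}.
\end{equation}

Let $Z_k$ consist of the zero sequence and the $k$ weakly null sequences $\bigl(i^{-1/p}(x_n^{(i)}-g_i)\bigr)_n$, $i\le k$. Let $(n_k)$ be given by Theorem~\ref{select}. We claim that $(x_{n_k})$ is the required subsequence. Let $y_i=x_{n_{k_i}}$, where $k_1<k_2<\cdots$. Note that $n_{k_i}\ge k_i\ge i$. With $g$ to be specified below, write
\begin{equation}\label{eq:three}
  y_i-g=\bigl(y_i-y_i^{(i)}\bigr)+\bigl(y_i^{(i)}-g_i\bigr)+(g_i-g).
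\end{equation}

The series $\sum i^{-1/p}\bigl(y_i-y_i^{(i)}\bigr)$ converges a.u.\ by \eqref{eq:unif} and Lemma~\ref{routine}\eqref{r-BC}. Next, \eqref{eq:unif} gives $\bignorm{i^{-1/p}(y_i^{(i)}-g_i)}_2^2\le4(\beta_i+2^{-i})$. Choose from $Z_k$ the $i$-th sequence if $k=k_i$, and the zero sequence for all other~$k$. By the choice of $(n_k)$, the series $\sum i^{-1/p}\bigl(y_i^{(i)}-g_i\bigr)$ converges a.u. Lemma~\ref{routine}\eqref{r-kron} now takes care of the first two terms in~\eqref{eq:three}. It remains to find $g$ such that
\begin{equation}\label{eq:drift}
  m^{-1/p}\sum_{i=1}^m(g_i-g)\to0\quad\text{a.u.}
\end{equation}
This no longer involves the subsequence $(y_i)$.

If $v_n\to v$ weakly in $L_2(\M)$, then $\norm{v}_r\le\limsup\norm{v_n}_r$ for every $r\ge1$, because suitable convex combinations of the tails of $(v_n)$ converge to $v$ in measure. For $l\ge2$, the operator $h_l=g_l-g_{l-1}$ is the weak limit of $x_n\chi(l-1<\abs{x_n}^p\le l)$. Hence $\norm{h_l}_1\le l^{1/p}(\alpha_{l-1}-\alpha_l)$, and
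\begin{equation}\label{eq:h}
  \sum_{l\ge2}l^{1-1/p}\norm{h_l}_1\le\sum_{l\ge2}l(\alpha_{l-1}-\alpha_l)\le2.
\end{equation}

Suppose that $p\ge1$. Then $\sum\norm{h_l}_1<\infty$, so by Corollary~\ref{abs} the sequence $(g_i)$ converges a.u.\ to $g=g_1+\sum_{l\ge2}h_l$. Since $\norm{g_i}_p\le1$ for all~$i$, we have $g\in L_p(\M)$. If $p=1$, then \eqref{eq:drift} follows from the first part of Lemma~\ref{routine}\eqref{r-kron}. If $p>1$, then \eqref{eq:h} gives
\begin{displaymath}
  \sum_ii^{-1/p}\norm{g_i-g}_1\le\sum_{l\ge2}\norm{h_l}_1\sum_{i<l}i^{-1/p}<\infty.
\end{displaymath}
If $p<1$, we take $g=0$. Then $\norm{g_1}_1\le1$, and \eqref{eq:h} gives
\begin{displaymath}
  \sum_ii^{-1/p}\norm{g_i}_1\le\sum_ii^{-1/p}+\sum_{l\ge2}\norm{h_l}_1\sum_{i\ge l}i^{-1/p}<\infty.
\end{displaymath}
In the last two cases, \eqref{eq:drift} follows from Corollary~\ref{abs} and the second part of Lemma~\ref{routine}\eqref{r-kron}.
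\end{proof}

\subsection{Koml\'os property in symmetric spaces}

Let $E$ be a symmetric Banach function space on $\bigl(0,\tau(1)\bigr)$. Recall that $E$ embeds continuously into $L_1+L_\infty$, and that $E(\M)=\{x\in L_0(\M) : \mu(x)\in E\}$ is a Banach space under the norm $\norm{\mu(x)}_E$; see~\cite{KS:08}. As in \cite{GTX:17}, $E$ has the \term{weak $\sigma$-Fatou property} if it contains the a.e.\ limits of its positive increasing norm bounded sequences. The following is an operator counterpart of \cite[Theorem~5.9 and Corollary~5.21]{GTX:17}.

\begin{corollary}\label{symm}
Suppose that either $\tau(1)<\infty$ or $\norm{\chi_{(0,t)}}_E\to\infty$ as $t\to\infty$. For every bounded sequence $(x_n)$ in $E(\M)$ there are $g\in L_0(\M)$ and a subsequence such that the Ces\`aro means of each further subsequence converge a.u.\ to~$g$. If $E$ has the weak $\sigma$-Fatou property, then $g\in E(\M)$.
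\end{corollary}

\begin{proof}
Fix $j\in\mathbb N$ and put $x_{n,j}=x_n\chi(\abs{x_n}>\frac1j)$, so that $\norm{x_n-x_{n,j}}_\infty\le\frac1j$. The trace $t_n$ of $\chi(\abs{x_n}>\frac1j)$ satisfies $\frac1j\chi_{(0,t_n)}\le\mu(x_n)$. Thus $(t_n)$ is bounded, and so is $\norm{x_{n,j}}_1=\int_0^{t_n}\mu_t(x_n)\,dt$. Apply Theorem~\ref{main} to $(x_{n,j})_n$ for $j=1,2,\dots$ in turn, call the limits~$g_j$, and pass to the diagonal subsequence.

Let $(s_m)$ be the Ces\`aro means of a further subsequence. For all $j$ and $\varepsilon>0$, there is a projection $e$ with $\tau(e^\perp)\le\varepsilon$ and $\limsup_m\norm{(s_m-g_j)e}_\infty\le\frac1j$. By Lemma~\ref{routine}\eqref{r-cauchy}, $(s_m)$ converges a.u.\ to some~$g$. As $g-g_j$ is a limit in measure of operators of norm at most~$\frac1j$, we have $\norm{g-g_j}_\infty\le\frac1j$ for all~$j$. Hence $g$ does not depend on the further subsequence.

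Finally, $\mu(g)\le\liminf_m\mu(s_m)$ by \cite[Lemma~3.4]{FK:86}, and the functions $\inf_{m\ge k}\mu(s_m)$ form an increasing norm bounded sequence in~$E$. This yields the last claim.
\end{proof}

\begin{example}
\emph{The assumption on $E$ cannot be dropped.} Let $\M=L_\infty(0,\infty)$ and suppose that $\norm{\chi_{(0,t)}}_E$ stays bounded. Then $(\chi_{(0,n)})$ is bounded in~$E$. The Ces\`aro means of any subsequence tend to $1$ pointwise and have bounded supports, so they do not even converge in measure.
\end{example}

In the commutative case, Berkes \cite{Berkes:90} showed that the subsequence in Theorem~\ref{kom} may be chosen to work in every order. Our selection uses the order of the terms, so we ask the following.

\begin{problem}
Can the subsequence in Theorem~\ref{main} be chosen so that the conclusion holds for all its permutations?
\end{problem}

\section{Unconditional subsequences}\label{sec:unc}

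In this section, $\M$ is an arbitrary von Neumann algebra, $1<p<\infty$, and $L_p(\M)$ is Haagerup's space, with norm denoted by~$\norm{\cdot}$. It is reflexive, its dual is $L_{p'}(\M)$, where $\frac1p+\frac1{p'}=1$, and for semifinite $\M$ it is isometric to the space used above. We need one more fact about it; see \cite[Lemma~4.8]{FK:86} and \cite{PX:03}. There is a von Neumann algebra $\N$ with a faithful normal semifinite trace $\tau$ such that $L_p(\M)$ is a $*$-invariant linear subspace of $L_0(\N)$ and
\begin{equation}\label{eq:haag}
  \mu_t(x)=t^{-1/p}\norm{x}\quad\text{for all }x\in L_p(\M)\text{ and }t>0.
\end{equation}
Below, $\mu_t$, $\norm{\cdot}_1$, $\norm{\cdot}_2$ and $\norm{\cdot}_\infty$ refer to $(\N,\tau)$.

Assume that $1<p<2$. Then $t^{-1/p}$ is integrable near zero and square integrable near infinity. Hence $L_p(\M)\subseteq L_1(\N)+L_2(\N)$, and each $w\in L_2(\N)\cap\N$ defines a bounded functional $x\mapsto\tau(wx)$ on $L_p(\M)$.

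Let $d_1,\dots,d_m$ be self-adjoint elements of $L_p(\M)$ and let $\varepsilon_1,\dots,\varepsilon_m$ be signs. Put $s_k=d_1+\dots+d_k$, and define Cuculescu's decreasing projections by
\begin{displaymath}
  f_0=1,\qquad f_k=f_{k-1}-\chi\bigl(\abs{f_{k-1}s_kf_{k-1}}>1\bigr).
\end{displaymath}
Write $f_{k-1}s_kf_{k-1}=v_k+b_k$, where $v_k$ and $b_k$ are the spectral parts corresponding to $[-1,1]$ and to its complement. Thus $v_k=f_ks_kf_k$, and the support of $b_k$ is $f_{k-1}-f_k$. By~\eqref{eq:haag}, this support has finite trace, $b_k\in L_1(\N)$, and $v_k\in L_2(\N)$. Put $v_0=0$ and $a_k=v_k-v_{k-1}$, so that
\begin{equation}\label{eq:gundy}
  f_{k-1}d_kf_{k-1}=a_k+b_k.
\end{equation}
Finally, let $(q_k)$ be the $1$-reduced sums of $(\varepsilon_ka_k)$, and put
\begin{displaymath}
  u_k=\sum_{j\le k}\sgn b_j\quad\text{and}\quad w_k=f_kq_kf_k,
\end{displaymath}
with $u_0=w_0=0$. We call $u_k$, $v_k$ and $w_k$ the \term{test operators} at step~$k$. They are self-adjoint contractions lying in $L_2(\N)$, and they depend only on $d_j$ and $\varepsilon_j$ with $j\le k$.

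The next lemma is modelled on the weak type inequality for noncommutative martingale transforms \cite{Ran:02}, and \eqref{eq:gundy} is a form of Gundy's decomposition; cf.~\cite{PR:06,JOW:18}. The point is that Theorem~\ref{max} lets us replace the martingale property with three scalar conditions at each step.

\begin{lemma}\label{transform}
For $1<p<2$, there is a constant $K_p$ with the following property. If $\norm{s_m}\le1$ and
\begin{displaymath}
  \bigabs{\tau(u_{k-1}d_k)},\ \bigabs{\tau(v_{k-1}d_k)},\ \bigabs{\tau(w_{k-1}d_k)}\le2^{-k}
  \quad\text{for }k=1,\dots,m,
\end{displaymath}
then $\bignorm{\sum_{k=1}^m\varepsilon_kd_k}\le K_p$.
\end{lemma}

\begin{proof}
Put $f=f_m$ and $B=\sum_k\norm{b_k}_1$. Since $\abs{b_k}\ge f_{k-1}-f_k$, we have $\tau(f^\perp)\le B$. Also, $\abs{u_m}=f^\perp$ and $\norm{b_k}_1=\tau\bigl((u_k-u_{k-1})s_k\bigr)$. Summation by parts and \eqref{eq:haag} give
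\begin{displaymath}
  B=\tau(u_ms_m)-\sum_k\tau(u_{k-1}d_k)\le\int_0^Bt^{-1/p}\,dt+1=p'B^{1/p'}+1.
\end{displaymath}
As $B$ is finite, it follows that $B\le B_p$ for a constant $B_p>0$ depending only on~$p$.

By~\eqref{eq:gundy}, every contraction $x$ in $L_2(\N)$ satisfies
\begin{displaymath}
  \bigabs{\tau(xa_k)}\le\bigabs{\tau(f_{k-1}xf_{k-1}d_k)}+\norm{b_k}_1.
\end{displaymath}
Taking $x=v_{k-1}$ and $x=q_{k-1}$, we get
\begin{equation}\label{eq:cross}
  \sum_k\bigabs{\tau(v_{k-1}a_k)}\le1+B_p
  \quad\text{and}\quad
  \sum_k\bigabs{\tau(q_{k-1}a_k)}\le1+B_p.
\end{equation}
Since $\mu_t(v_m)\le\min\{1,t^{-1/p}\}$, we have $\norm{v_m}_2^2\le\frac2{2-p}$. Therefore,
\begin{displaymath}
  \sum_k\norm{a_k}_2^2=\norm{v_m}_2^2-2\sum_k\tau(v_{k-1}a_k)\le\tfrac2{2-p}+2+2B_p.
\end{displaymath}
Put $a=\sum\varepsilon_ka_k$, $b=\sum\varepsilon_kb_k$ and $y=\sum\varepsilon_kd_k$. By Theorem~\ref{max}\eqref{max2} and~\eqref{eq:cross}, $\mu_{A_p}(a)\le1$, where $A_p=\frac2{2-p}+4+4B_p$. From $\norm{b}_1\le B_p$ we get $\mu_{B_p}(b)\le1$. Since $f\le f_{k-1}$ for all~$k$, \eqref{eq:gundy} yields
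\begin{displaymath}
  y=faf+fbf+fyf^\perp+f^\perp y.
\end{displaymath}
The function $\mu_{B_p}$ vanishes on each of the last two terms, because $\tau(f^\perp)\le B_p$. Hence $\mu_t(y)\le2$ for $t=A_p+3B_p$. By~\eqref{eq:haag}, $\norm{y}\le2(A_p+3B_p)^{1/p}$.
\end{proof}

A \term{normalized weakly null tree} in a Banach space is a family of unit vectors $x_{n_1,\dots,n_k}$, indexed by the nonempty finite increasing sequences of positive integers, which is weakly null in the last index when the other indices are fixed. Its \term{branches} are the sequences $(x_{n_1,\dots,n_k})_{k\ge1}$, where $n_1<n_2<\cdots$. A space has the \term{unconditional tree property} (\term{UTP}) if, for some~$C$, every such tree has a $C$-unconditional branch. This property clearly passes to subspaces.

\begin{theorem}\label{utp}
For $1<p<2$, the space $L_p(\M)$ has the UTP, with a constant depending only on~$p$.
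\end{theorem}

\begin{proof}
Let $D_k$ be a finite $2^{-k-1}$-net in the closed unit disc. Given a normalized weakly null tree, we choose a branch $(z_k)$ inductively. Suppose that $z_1,\dots,z_{k-1}$ have been chosen. Each choice of $c_j\in D_j$ and $\varepsilon_j=\pm1$ for $j<k$ determines three test operators at step $k-1$, for the sequence $d_j=\re(c_jz_j)$. This gives finitely many bounded functionals on $L_p(\M)$. As the candidates for $z_k$ form a weakly null sequence, all but finitely many of them satisfy $\abs{\tau(wz_k)}\le2^{-k}$ for each of these test operators~$w$. Since $w$ is self-adjoint, this implies
\begin{displaymath}
  \bigabs{\tau\bigl(w\re(cz_k)\bigr)}\le2^{-k}\quad\text{for all }c\in D_k.
\end{displaymath}
Taking a late enough candidate at each step, we may also ensure, by Mazur's standard argument, that $(z_k)$ is basic with constant at most~$2$.

Suppose that $\bignorm{\sum_{k\le m}c_kz_k}\le\frac14$, and let $(\varepsilon_k)$ be signs. Then $\abs{c_k}\le1$. Pick $c_k'\in D_k$ with $\abs{c_k-c_k'}\le2^{-k-1}$. The operators $d_k=\re(c_k'z_k)$ satisfy the assumptions of Lemma~\ref{transform}, so that $\bignorm{\re\sum\varepsilon_kc_kz_k}\le K_p+\frac12$. Replacing $c_k$ with $-ic_k$ gives the same bound for the imaginary part. Thus $\bignorm{\sum\varepsilon_kc_kz_k}\le2K_p+1$, and $(z_k)$ is $(8K_p+4)$-unconditional.
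\end{proof}

Applied to the tree $x_{n_1,\dots,n_k}=x_{n_k}$, this already answers the question from~\cite{HRS:03}. For the rest of Theorem~\ref{main-unc}, we use a theorem of Johnson and Zheng.

\begin{theorem}[\cite{JZ:08}]\label{JZ}
Let $X$ be a separable reflexive Banach space with the UTP. Then $X^*$ and all quotients of $X$ have the UTP, and $X$ embeds isomorphically into a reflexive space with an unconditional basis.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main-unc}]
Let $X$ be a separable closed subspace of $L_p(\M)$. We may view all spaces as real ones. Indeed, a real-linear embedding $J\colon X\to Z$ gives the complex-linear embedding $x\mapsto Jx-iJ(ix)$ into the complexification of~$Z$.

The case $p=2$ is trivial. If $p<2$, then $X$ has the UTP by Theorem~\ref{utp}. If $p>2$, then $X^*$ is a separable quotient of $L_{p'}(\M)$. Lifting a dense sequence in its unit ball, we see that $X^*$ is a quotient of a separable closed subspace of $L_{p'}(\M)$. By Theorems~\ref{utp} and~\ref{JZ}, $X^*$ has the UTP, and hence so does~$X$. In either case, Theorem~\ref{JZ} provides the embedding.

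The last assertion follows because, in a space with an unconditional basis, a seminormalized weakly null sequence has a subsequence equivalent to a block sequence of the basis.
\end{proof}

\begin{remark}
Both assertions of Theorem~\ref{main-unc} fail for $p=1$, even for commutative~$\M$; see~\cite{JMS:07}.
\end{remark}

\section{Ces\`aro means in Banach lattices}\label{sec:BL}

We now return to the setting of~\cite{GTX:17}. Let $X$ be a real Banach lattice and $X^u$ its universal completion. A sequence $(x_n)$ \term{uo-converges} to $x$ if $\abs{x_n-x}\wedge y$ converges to zero in order for each $y\in X_+$. We use two facts from \cite[Corollary~3.12 and Lemma~3.14]{GTX:17}. First, a sequence in $X$ is uo-Cauchy iff it converges in order in~$X^u$, and it uo-converges to $x\in X$ iff that order limit is~$x$. Second, order limits of sequences in $X^u$ are preserved by taking Ces\`aro means.

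Order convergent sequences are order bounded. Hence, if the Ces\`aro means of $(x_n)$ are uo-Cauchy, then
\begin{equation}\label{eq:lin}
  \text{there is }u\in X^u_+\text{ such that }\abs{x_n}\le nu\text{ for all }n.
\end{equation}

\subsection{Koml\'os properties and Koml\'os sets}

Call a sequence \term{hereditarily Ces\`aro} if the Ces\`aro means of each of its subsequences are uo-Cauchy. In the terminology of \cite{GTX:17}, $X$ has the \term{pre-Koml\'os property} if every bounded sequence has a hereditarily Ces\`aro subsequence. It has the \term{Koml\'os property} if the subsequence can be chosen so that all these means uo-converge to one element of~$X$. The following answers \cite[Problem~5.26]{GTX:17}.

\begin{proposition}
If $(x_n)$ is hereditarily Ces\`aro, then the Ces\`aro means of all its subsequences have the same order limit in~$X^u$. Consequently, if every norm bounded uo-Cauchy sequence in $X$ is uo-convergent, then the pre-Koml\'os property of $X$ implies the Koml\'os property.
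\end{proposition}

\begin{proof}
Let $u$ be as in~\eqref{eq:lin}. For an infinite set $A\subseteq\mathbb N$, let $\sigma(A,N)$ be the mean of $x_n$ over $n\in A\cap[1,N]$, and let $\sigma(A)$ be its order limit in $X^u$ as $N\to\infty$. Given infinite sets $A$ and~$B$, choose $N_1<N_2<\cdots$ so that each of them has at least $jN_j^2$ elements in $(N_j,N_{j+1}]$. Let $C$ agree on this interval with $A$ for odd~$j$, and with $B$ for even~$j$.

For odd~$j$, let $a_j$ and $c_j$ be the numbers of elements of $A$ and $C$ in $[1,N_{j+1}]$. The two sets differ there only within $[1,N_j]$. Hence $\abs{a_j/c_j-1}\le\frac1j$ and
\begin{displaymath}
  \bigabs{\sigma(C,N_{j+1})-\tfrac{a_j}{c_j}\sigma(A,N_{j+1})}\le\tfrac1{c_j}N_j^2u\le\tfrac1ju.
\end{displaymath}
It follows that $\sigma(C)=\sigma(A)$. Even values of $j$ give $\sigma(C)=\sigma(B)$. The second assertion is immediate from the first.
\end{proof}

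A set $C\subseteq X$ is a \term{Koml\'os set} if each sequence in $C$ has a subsequence for which the Ces\`aro means of all further subsequences uo-converge to one point of~$C$. Convex Koml\'os sets were shown to be bounded under additional assumptions on $X$ in \cite[Theorem~5.23]{GTX:17}, and for $C\subseteq X_+$ in~\cite{EEG:18}. No assumption is needed; this answers \cite[Problem~5.27]{GTX:17}.

\begin{theorem}
In any Banach lattice, convex Koml\'os sets are norm bounded.
\end{theorem}

\begin{proof}
Suppose that $C$ is an unbounded convex Koml\'os set. After a translation, $0\in C$. Pick $x_n\in C$ with $\norm{x_n}\ge4^n$. Passing to a subsequence, we may assume~\eqref{eq:lin}. For $a\in\ell_\infty$, the series $Ta=\sum2^{-n}a_nx_n$ converges in order in~$X^u$, and $\abs{Ta}\le2\norm{a}_\infty u$.

If $0\le a_n\le1$ for all~$n$, then the partial sums lie in~$C$. Some subsequence of them has Ces\`aro means which uo-converge to a point of~$C$, and this point must be~$Ta$. By linearity, $T$ maps $\ell_\infty$ into~$X$.

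The graph of $T\colon\ell_\infty\to X$ is closed. Indeed, let $a^k\to0$ and $Ta^k\to x$ in norm. A subsequence of $(Ta^k)$ converges to $x$ in order in~$X$, hence in~$X^u$, and the estimate above forces $x=0$. Thus $T$ is bounded. But $T$ sends the $n$-th unit vector to $2^{-n}x_n$, whose norm is at least~$2^n$.
\end{proof}

\subsection{Weakly Banach-Saks operators}

An operator is \term{weakly Banach-Saks} if the image of each weakly null sequence has a subsequence whose Ces\`aro means converge in norm. Let $0\le S\le T\colon X\to Y$, where $Y$ is order continuous. If $T$ is Banach-Saks, then so is~$S$; see \cite{FR:06,FT:08}. For weakly Banach-Saks operators, this was proved in \cite[Theorem~6.20 and Proposition~6.21]{GTX:17} when $X$ has the W1 property or the subsequence splitting property, and \cite[Problem~6.22]{GTX:17} asks whether the assumptions can be removed. We show that those on $X$ cannot.

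\begin{theorem}
There exist separable Banach lattices $X$ and~$Y$, with $X$, $X^*$, $Y$ and $Y^*$ order continuous, and operators $0\le S\le T\colon X\to Y$ such that $T$ is weakly Banach-Saks and $S$ is not.
\end{theorem}

\begin{proof}
Let $D=\{-1,1\}^{\mathbb N}$ with its Haar measure. Let $r_n$ be the coordinate functions on~$D$, and $r_F=\prod_{n\in F}r_n$ for finite $F\subset\mathbb N$. We use Bonami's inequality \cite{Bonami:70}: for $q\ge2$,
\begin{equation}\label{eq:bon}
  \bignorm{\textstyle\sum_Fa_Fr_F}_{L_q}^2\le\sum_F(q-1)^{\abs{F}}a_F^2.
\end{equation}

Fix $i\in\mathbb N$, and put $\rho_i=2^{-i}$ and $\theta_i=\rho_i^2/(1+\rho_i^2)$. Let $\mathbb P_i$ be the product measure on $\{0,1\}^{\mathbb N}$ under which each coordinate $t_n$ has mean~$\theta_i$. The functions
\begin{displaymath}
  \varphi_{i,n}=\frac{t_n-\theta_i}{\sqrt{\theta_i(1-\theta_i)}}=\rho_i\,\frac{t_n-\theta_i}{\theta_i}
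\end{displaymath}
have finite products $\varphi_{i,F}$ which form an orthonormal basis of $L_2(\mathbb P_i)$. Since $2i\rho_i^2\le1$, it follows from \eqref{eq:bon} that $S_i\varphi_{i,F}=\rho_i^{\abs{F}}r_F$ defines a bounded operator $S_i\colon L_2(\mathbb P_i)\to L_{2i}(D)$. If $f$ depends on finitely many coordinates, then $S_if(\omega)$ is the integral of $f$ against the product probability under which $t_n$ has mean $\theta_i(1+\omega_n)$. By density, $S_i\ge0$.

Put $T_if(\omega)=S_if(\omega)+S_if(-\omega)$. Then $0\le S_i\le T_i$, and $T_i\varphi_{i,F}=0$ when $\abs{F}=1$. Therefore \eqref{eq:bon} gives
\begin{equation}\label{eq:small}
  \bignorm{T_if-2\textstyle\int f\,d\mathbb P_i}_{L_{2i}}\le4i\rho_i^2\norm{f}_{L_2}.
\end{equation}
Let $X_i$ be $L_2(\mathbb P_i)$ with the equivalent lattice norm $\norm{f}_{L_1}+\rho_i\norm{f}_{L_2}$, and put
\begin{displaymath}
  X=\Bigl(\bigoplus_iX_i\Bigr)_{c_0},\qquad Y=\Bigl(\bigoplus_iL_{2i}(D)\Bigr)_{c_0}.
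\end{displaymath}
These are $c_0$-sums of separable reflexive lattices, so they are separable, and they and their duals are order continuous. By~\eqref{eq:small}, the norms of $T_i$ on~$X_i$, and hence those of~$S_i$, are uniformly bounded. Let $S=\bigoplus S_i$ and $T=\bigoplus T_i$.

Let $H$ be the Hilbert sum of the spaces $L_2(\mathbb P_i)$. Since $\sum(i\rho_i)^2<\infty$, the map
\begin{displaymath}
  (f_i)\mapsto\Bigl(\bigl(\textstyle\int f_i\,d\mathbb P_i\bigr)_i,\ (i\rho_i^2f_i)_i\Bigr)
\end{displaymath}
is bounded from $X$ to $c_0\oplus H$. By~\eqref{eq:small}, $T$ factors through this map. Every weakly null sequence in $c_0\oplus\ell_2$ has a subsequence which differs by a norm null sequence from a disjoint one, and whose Ces\`aro means are therefore norm null. Thus $T$ is weakly Banach-Saks.

Let $x_n\in X$ have $i$-th coordinate $\rho_i^{-1}\varphi_{i,n}$ for $i\le n$, and zero for $i>n$. Then $\norm{x_n}\le3$, and $(x_n)$ is weakly null in each coordinate, hence weakly null in~$X$. The $i$-th coordinate of $Sx_n$ is $r_n$ for $i\le n$, and zero otherwise. Consider any $n_1<n_2<\cdots$. On the set where $r_{n_1}=\dots=r_{n_{2m}}=1$, which has measure $2^{-2m}$, the $m$-th coordinate of $\frac1{2m}\sum_{k\le2m}Sx_{n_k}$ is at least~$\frac12$. Its norm in $L_{2m}(D)$ is thus at least~$\frac14$. The Ces\`aro means of $(Sx_{n_k})$ are weakly null but not norm null, so they do not converge.
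\end{proof}

The example relies on the presence of $c_0$ in~$Y$, which leaves the following question.

\begin{problem}
Let $Y$ be a KB-space and $0\le S\le T\colon X\to Y$, with $T$ weakly Banach-Saks. Is $S$ weakly Banach-Saks?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Aldous:77} D.~J. Aldous, Limit theorems for subsequences of arbitrarily-dependent sequences of random variables, \emph{Z. Wahrsch. Verw. Gebiete} 40 (1977), 59--82.

\bibitem{Batty:79} C.~J.~K. Batty, The strong law of large numbers for states and traces of a $W^*$-algebra, \emph{Z. Wahrsch. Verw. Gebiete} 48 (1979), 177--191.

\bibitem{Berkes:90} I.~Berkes, An extension of the Koml\'os subsequence theorem, \emph{Acta Math. Hungar.} 55 (1990), 103--110.

\bibitem{BKS:26} I.~Berkes, I.~Karatzas and W.~Schachermayer, Necessary and sufficient conditions for the lacunary/hereditary laws of large numbers, arXiv:2602.23124.

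\bibitem{Bonami:70} A.~Bonami, \'Etude des coefficients de Fourier des fonctions de $L^p(G)$, \emph{Ann. Inst. Fourier} 20 (1970), 335--402.

\bibitem{Chatterji:70} S.~D. Chatterji, A general strong law, \emph{Invent. Math.} 9 (1970), 235--245.

\bibitem{Cuculescu:71} I.~Cuculescu, Martingales on von Neumann algebras, \emph{J. Multivariate Anal.} 1 (1971), 17--27.

\bibitem{DDS:07} P.~G. Dodds, T.~K. Dodds and F.~A. Sukochev, Banach-Saks properties in symmetric spaces of measurable operators, \emph{Studia Math.} 178 (2007), 125--166.

\bibitem{EEG:18} E.~Y. Emelyanov, N.~Erkur\c{s}un-\"Ozcan and S.~G. Gorokhova, Koml\'os properties in Banach lattices, arXiv:1710.02580.

\bibitem{FK:86} T.~Fack and H.~Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, \emph{Pacific J. Math.} 123 (1986), 269--300.

\bibitem{FR:06} J.~Flores and C.~Ruiz, Domination by positive Banach-Saks operators, \emph{Studia Math.} 173 (2006), 185--192.

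\bibitem{FT:08} J.~Flores and P.~Tradacete, Factorization and domination of positive Banach-Saks operators, \emph{Studia Math.} 189 (2008), 91--101.

\bibitem{GTX:17} N.~Gao, V.~G. Troitsky and F.~Xanthos, Uo-convergence and its applications to Ces\`aro means in Banach lattices, \emph{Israel J. Math.} 220 (2017), 649--689; arXiv:1509.07914.

\bibitem{HRS:03} U.~Haagerup, H.~P. Rosenthal and F.~A. Sukochev, Banach embedding properties of non-commutative $L^p$-spaces, \emph{Mem. Amer. Math. Soc.} 163 (2003), no.~776.

\bibitem{HJP:16} G.~Hong, M.~Junge and J.~Parcet, Algebraic Davis decomposition and asymmetric Doob inequalities, \emph{Comm. Math. Phys.} 346 (2016), 995--1019.

\bibitem{HR} G.~Hong and \'E.~Ricard, Failure of almost uniformly convergence for noncommutative martingales, arXiv preprint, 2024.

\bibitem{JOW:18} Y.~Jiao, A.~Os\c{e}kowski and L.~Wu, Inequalities for noncommutative differentially subordinate martingales, \emph{Adv. Math.} 337 (2018), 216--259.

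\bibitem{JMS:07} W.~B. Johnson, B.~Maurey and G.~Schechtman, Weakly null sequences in $L_1$, \emph{J. Amer. Math. Soc.} 20 (2007), 25--36.

\bibitem{JZ:08} W.~B. Johnson and B.~Zheng, A characterization of subspaces and quotients of reflexive Banach spaces with unconditional bases, \emph{Duke Math. J.} 141 (2008), 505--518.

\bibitem{KS:08} N.~J. Kalton and F.~A. Sukochev, Symmetric norms and spaces of operators, \emph{J. Reine Angew. Math.} 621 (2008), 81--121.

\bibitem{Komlos:67} J.~Koml\'os, A generalization of a problem of Steinhaus, \emph{Acta Math. Acad. Sci. Hungar.} 18 (1967), 217--229.

\bibitem{PR:06} J.~Parcet and N.~Randrianantoanina, Gundy's decomposition for non-commutative martingales and applications, \emph{Proc. London Math. Soc.} 93 (2006), 227--252.

\bibitem{PX:97} G.~Pisier and Q.~Xu, Non-commutative martingale inequalities, \emph{Comm. Math. Phys.} 189 (1997), 667--698.

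\bibitem{PX:03} G.~Pisier and Q.~Xu, Non-commutative $L^p$-spaces, in \emph{Handbook of the Geometry of Banach Spaces}, Vol.~2, North-Holland, 2003, 1459--1517.

\bibitem{Ran:02} N.~Randrianantoanina, Non-commutative martingale transforms, \emph{J. Funct. Anal.} 194 (2002), 181--212.

\bibitem{Ran:03} N.~Randrianantoanina, Non-commutative subsequence principles, \emph{Math. Z.} 245 (2003), 625--644.

\bibitem{RX:03} Y.~Raynaud and Q.~Xu, On subspaces of non-commutative $L_p$-spaces, \emph{J. Funct. Anal.} 203 (2003), 149--196.

\bibitem{Revesz:65} P.~R\'ev\'esz, On a problem of Steinhaus, \emph{Acta Math. Acad. Sci. Hungar.} 16 (1965), 311--318.

\end{thebibliography}

\end{document}
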